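\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title{Striped configurations in the large volume limit\\ on curved surfaces and in planar containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the shape of the ambient space affects stripe formation for the two-dimensional sharp interface Ohta--Kawasaki functional at equal volume fractions. On a closed oriented surface dilated by a factor $L$, let $X(L)$ be the excess of the minimal energy over the bulk energy of flat stripes. Exactly three behaviours occur. If the surface has a foliation by geodesics with finitely many singular points, then either it is a torus and $X(L)$ is bounded, or it is a sphere and $X(L)\sim\frac{4\pi}{15}\log L$. In both cases minimizers converge, along subsequences, to stripes orthogonal to such a foliation. On every other surface, and in particular in genus at least two, $X(L)$ has order $L$. In planar containers with analytic boundary $X(L)$ has order $L$, except in discs and in annuli of constant width.
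\end{abstract}

\section{Introduction}

Let $M$ be a smooth, closed, connected, oriented Riemannian surface, or a bounded smooth planar domain. Let $M_L$ denote $M$ with all lengths multiplied by $L$. For $u\in BV(M_L;\{-1,1\})$ with $\int u=0$ we study
\begin{equation}\label{eq:F}
\F_L(u)=\frac13|Du|(M_L)+\frac12\int_{M_L}|\nabla v|^2,\qquad -\Delta v=u,
\end{equation}
where $v$ satisfies the Neumann condition if there is a boundary. This is the sharp interface Ohta--Kawasaki functional \cite{OK}, in which perimeter competes with Coulomb repulsion. The two coefficients are a normalization. Letting $L\to\infty$ is the same as strengthening the repulsion on the fixed space $M$.

Define $V:\R\to\R$ by $V(t)=(1-t^2)/2$ for $|t|\le1$ and $V(t+2)=-V(t)$, and set $U=\operatorname{sign}V=-V''$. For a unit vector $e\in\R^2$, the function $U(y\cdot e-c)$ describes stripes of width $2$ and energy density $1/2$. Their optimality in flat boxes was recently established by Reggiani, in every dimension.

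\begin{theorem}[\cite{R1,R2}]
On a flat square torus $\F_L(u)\ge\frac12|M_L|$. Equality holds exactly for the stripes $U(y\cdot e-c)$ that fit on the torus.
\end{theorem}

The container, however, is rarely adapted to the pattern. For a functional with anisotropic perimeter, Daneri and Runa \cite{DR21} asked what happens when the \emph{size} of a periodic box is prescribed, and showed that stripes persist. They also named non-flat surfaces as a direction for further work. Here we prescribe the \emph{shape} of the space, for the isotropic functional \eqref{eq:F}. Stripes may then have to bend, break or meet along grain boundaries. The total cost of this is
\[
X(L)=\min\F_L-\tfrac12|M_L|.
\]

By a \emph{geodesic foliation} of a closed surface we mean a locally Lipschitz line field $\pm e$, $|e|=1$, defined outside a finite and possibly empty set $S$, whose integral curves are geodesics. Our main result covers every metric.

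\begin{theorem}\label{T:closed}
Let $M$ be closed. There are $c,C>0$ such that the following holds for large $L$.
\begin{enumerate}[(i)]
\item If $M$ has no geodesic foliation, then $cL\le X(L)\le CL$. This is always the case if $\chi(M)<0$.
\item If $M$ is a torus with a geodesic foliation, then $|X(L)|\le C$.
\item If $M$ is a sphere with a geodesic foliation, then $X(L)=\big(\frac{4\pi}{15}+o(1)\big)\log L$.
\end{enumerate}
\end{theorem}

The foliation is produced by the pattern itself. The next statement applies in particular to minimizers in cases (ii) and (iii).

\begin{theorem}\label{T:pattern}
Let $M$ be closed, and let $\F_L(u_L)\le\frac12|M_L|+o(L)$ along a sequence $L\to\infty$. Then $\chi(M)\geq0$, and there is a geodesic foliation $\pm e$ with at most $2\chi(M)$ singular points such that, along a subsequence and for every $R>0$,
\begin{equation}\label{eq:pattern}
\int_M\ \inf_{c\in\R}\int_{\{y\in T_xM:\,|y|<R\}}\big|u_L(\exp_x(y/L))-U(y\cdot e(x)-c)\big|\,dy\,dx\longrightarrow0 .
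\end{equation}
\end{theorem}

In the plane the same three rates appear, and the exceptional shapes can be listed.

\begin{theorem}\label{T:plane}
Let $M\subset\R^2$ be a bounded connected domain with real analytic boundary, and let $L$ be large.
\begin{enumerate}[(i)]
\item If $M$ is a disc, then $X(L)=\big(\frac{2\pi}{15}+o(1)\big)\log L$.
\item If $M$ is an annulus bounded by two parallel curves, then $|X(L)|\le C$.
\item In all other cases $cL\le X(L)\le CL$.
\end{enumerate}
In cases (i) and (ii) minimizers satisfy \eqref{eq:pattern} with $e=\nabla\dist(\cdot,\partial M)$.
\end{theorem}

\begin{remark}
On a torus the alternative is decided by the geodesic flow. By KAM theory, all metrics close enough to a flat one in a high $C^k$ norm have a geodesic foliation. Tori with a large bump, whose top lies on no minimal geodesic, have none \cite{Ban}. Spheres of revolution fall under case (iii) of Theorem \ref{T:closed}. In the linear regime we obtain only the order of $X(L)$, and we do not know whether $X(L)/L$ converges.
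\end{remark}

No assumption is made on the topology of the interfaces, and no phase function is given in advance. The proofs rest on three new steps.
\begin{itemize}
\item A linear rigidity estimate turns any configuration of small excess into a curl-free wave vector, defined up to sign outside a controlled set of defects.
\item At all intermediate scales the singularities of the orientation have \emph{positive} degree. This rules out negative Euler characteristic and gives the sharp logarithm. Away from these singularities we show that the limit orientation is geodesic.
\item The Riccati equation along the leaves shows that every geodesic foliation has the same logarithmic bending energy. This gives a matching upper bound for every metric.
\end{itemize}

\subsection{Scientific context}

Exact stripe formation for competing interactions was proved near the ferromagnetic threshold in \cite{GS,DR19,DR21}, following also \cite{GR}, and for isotropic power laws in \cite{DR24}. For Coulomb repulsion, uniform distribution of the energy is due to \cite{ACO} and optimality of stripes to \cite{R1,R2}. All these results concern flat tori or cubes. On the round sphere, \cite{Top,CTT} treat weak repulsion and axisymmetric critical points. The role of geodesics and of positive disclinations is familiar from continuum models of smectics \cite{BK,SVKN}.

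The closest result on curved stripes is that of Peletier and Veneroni \cite{PV}. For a planar model with Wasserstein repulsion they derive a bending energy, and find that bounded excess forces a tubular domain. In that regime there are neither disclinations nor grain boundaries. For the Aviles--Giga functional, Jabin, Otto and Perthame \cite{JOP} classify the states without walls and the domains that support them. Goldman, Merlet, Pegon and Serfaty \cite{GMPS} classify these states for line fields in the plane. Theorem \ref{T:plane} is a microscopic counterpart of \cite{JOP}. Theorem \ref{T:closed} differs from Ginzburg--Landau theory on surfaces \cite{IJ}, where both signs of the Euler characteristic cost a logarithm.

We borrow the following tools. Lemma \ref{L:cal} is the calibration of \cite{R2}, with a curvature term and a modified profile for large fields. We quote the structure theorem of \cite{GMPS}. The compactness step in Proposition \ref{P:blow} combines the entropy method of \cite{DKMO}, the trigonometric entropies of \cite{GMPS} and an interaction identity as in \cite{GL}. The lifting argument in Section \ref{S:proof} follows \cite{BN}.

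\section{Notation and preliminary results}

Until Section \ref{S:plane} the surface $M$ is closed. Constants depend only on $M$ unless indicated, and $L$ is large. The Gauss curvature $K$ of $M_L$ satisfies $|K|\le CL^{-2}$. We write $e_\theta=(\cos\theta,\sin\theta)$, and $\perp$ denotes rotation by $\pi/2$.

The potential $v$ lies in $W^{2,p}$ for all $p<\infty$. Since $|\Delta v|=1$, its gradient is nonzero almost everywhere. Set
\[
r=|\nabla v|,\quad n=\nabla v/r,\quad\tau=n^\perp,\quad A=D^2v[n,n],\quad B=D^2v[\tau,\tau],\quad m=D^2v[n,\tau].
\]
Then $A+B=-u$. Let $h(r)=(3r-r^3)/2$ for $r\le1$ and $h(r)=2r/(1+r^2)$ for $r\ge1$, and put
\[
a=\frac hr-h',\qquad W=\frac{h'}3+\frac{r^2-1}2,\qquad G(r)=\int_0^ra(t)t\,dt .
\]
For $r\le1$ we have $a=r^2$ and $W=0$. For $r\ge1$ we have $a=4r^2/(1+r^2)^2\ge r^{-2}$ and $W\ge(r^2-1)/3$. As $0\le h\le1$, the measure
\[
\mu=\tfrac13\big(|Du|-h(r)\,n\cdot Du\big)+\big(\tfrac13a(r)(B^2+m^2)+W(r)\big)\,\mathrm{vol}
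\]
is nonnegative.

\begin{lemma}\label{L:cal}
One has $\F_L(u)=\frac12|M_L|+\mu(M_L)+\frac13\int KG(r)$. In particular
\begin{equation}\label{eq:cal}
\big|\F_L(u)-\tfrac12|M_L|-\mu(M_L)\big|\le C+C\mu(M_L)/L .
\end{equation}
\end{lemma}

\begin{proof}
We have $\int hn\cdot Du=-\int u\dv(hn)$ and
\[
-u\dv(hn)=(A+B)\big(h'(A+B)+aB\big)=h'+a(B^2+m^2)+a\det D^2v.
\]
For smooth $v$, Bochner's formula gives
\begin{equation}\label{eq:boch}
\dv\big(G(r)r^{-2}(\Delta v\,\nabla v-D^2v\,\nabla v)\big)=a\det D^2v-KG(r).
\end{equation}
By approximation, $\int a\det D^2v=\int KG$ in general, and the identity follows. For \eqref{eq:cal} use $G\le C(1+W)$.
\end{proof}

An \emph{entropy} is a smooth $\pi$-periodic map $\Phi:\R\to\R^2$ with $\Phi'(\theta)$ parallel to $e_\theta$. A measurable map $q=e^{2i\theta}$ on a planar domain $O$ is a \emph{zero-state} if $\dv\Phi(\theta)=0$ for every entropy.

\begin{theorem}[{\cite[Theorem 1.2]{GMPS}}]\label{T:GMPS}
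A zero-state is locally Lipschitz outside a locally finite set $S\subset O$. For $y\notin S$ it is constant on the component of $(y+\R e_{\theta(y)})\cap(O\setminus S)$ through $y$. For each $y_0\in S$, either $e_\theta=\pm(y-y_0)/|y-y_0|$ on a small disc centred at $y_0$, or this holds on one half of the disc and $q$ is Lipschitz on the other half.
\end{theorem}

The degree of $q$ at $y_0$ is $2$ in the first case and $1$ in the second. We call it the \emph{charge} of $y_0$.

\begin{lemma}\label{L:entire}
A zero-state on $\R^2$ has total charge at most $2$ and satisfies $|\nabla\theta|\le C/\dist(\cdot,S)$. It is constant if $S=\emptyset$. To each unit of charge at $y_0$ corresponds a half-plane, with $y_0$ on its boundary, on which $e_\theta=\pm(y-y_0)/|y-y_0|$. These half-planes have disjoint interiors.
\end{lemma}

\begin{proof}
All but countably many rays of a half-disc in Theorem \ref{T:GMPS} avoid the rest of $S$. So the formula extends to a half-plane. Radial fields with different centres cannot agree on an open set, and three half-planes cannot be pairwise disjoint. The gradient bound holds because the segments of constancy do not cross outside $S$.
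\end{proof}

We also need a standard property of the eikonal equation.

\begin{lemma}\label{L:eik}
Let $\phi$ be defined on a small geodesic ball $B_\delta\subset M$. Suppose it is a locally uniform limit of smooth functions $\phi_i$ with $|\nabla\phi_i|\to1$ locally uniformly. Then $\phi\in C^{1,1}_{\rm loc}$, $|D^2\phi|\le C/\delta$ on $B_{\delta/2}$, and the gradient lines of $\phi$ are geodesics.
\end{lemma}

\begin{proof}
Fix $x\in B_{\delta/2}$. The unit speed gradient lines of $\phi_i$ through $x$ subconverge to a $1$-Lipschitz curve $\gamma$ with $\phi(\gamma(t))=\phi(x)+t$ for $|t|\le\delta/4$. Since $\phi$ is $1$-Lipschitz, $\gamma$ is a geodesic. With $x_\pm=\gamma(\pm\delta/4)$,
\[
\phi(x_+)-\dist(\cdot,x_+)\le\phi\le\phi(x_-)+\dist(\cdot,x_-),
\]
with equality at $x$. Near $x$ both barriers have Hessian bounded by $C/\delta$. So $\phi$ is semiconvex and semiconcave with this constant.
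\end{proof}

A Lipschitz unit field $e$ is geodesic exactly when the dual form $e^\flat$ is closed. Hence every geodesic foliation satisfies $|\nabla e|\le C(1+1/\dist(\cdot,S))$ on $M$.

\section{Key features of layered configurations}

This section contains the upper bounds.

\begin{lemma}\label{L:fibre}
One has $X(L)\le CL$.
\end{lemma}

\begin{proof}
Take a fine triangulation of $M$. On each triangle choose Fermi coordinates whose geodesic coordinate lines are transversal to the sides. In $M_L$ the triangle becomes $\{t_-(s)<t<t_+(s)\}$, with $t_\pm$ uniformly Lipschitz and metric $dt^2+J^2ds^2$.

Cut each fibre $\{s=\text{const}\}$ at the points of $2\Z$. On the piece contained in $[2j,2j+2]$, let $t_*$ be the median for the weight $J$. Set $u=(-1)^j$ below $t_*$ and $u=(-1)^{j+1}$ above it. Let $b$ be the multiple of $\partial_t$ which solves $\dv b=-u$ and vanishes at the ends of all pieces. Then $\int u=0$ and $\int|\nabla v|^2\le\int|b|^2$.

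Consider a full piece, recentred to $[-1,1]$, and suppose first that $J=1+\kappa t$. In the area variable $z\in[-1,1]$ we have $J^2=1+\kappa^2+2\kappa z$. Ignoring the slope of $t_*$, the energy per unit $s$ is
\[
\frac23\sqrt{1+\kappa^2}+\frac12\int_{-1}^1\frac{(1-|z|)^2}{1+\kappa^2+2\kappa z}\,dz=1+\frac2{15}\kappa^2+O(|\kappa|^3).
\]
In general $J_{tt}=-KJ$. So, with $\kappa=J_t/J$ at the midpoint, the energy per unit area of a full piece is
\begin{equation}\label{eq:cell}
\tfrac12+\tfrac1{15}\kappa^2+O\big(|\kappa|^3+L^{-2}+|\partial_st_*/J|^2\big).
\end{equation}
Here $|\kappa|+|\partial_st_*|\le C/L$, so the full pieces contribute $O(1)$ to the excess. The other pieces and the sides of the triangles contribute $O(L)$.
\end{proof}

Now let $\pm e$ be a geodesic foliation, $\kappa=\dv e$ and $d=\dist(\cdot,S)$. The connection form of the frame $(e,e^\perp)$ is $\kappa(e^\perp)^\flat$. Hence $\dv(\kappa e)=-K$ outside $S$. In the bi-Lipschitz flow coordinates of $e$ this is the Riccati equation $\partial_e\kappa=-\kappa^2-K$. Thus for $P\in C^1(\R)$
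\begin{equation}\label{eq:ric}
\dv(P(\kappa)e)=\kappa P(\kappa)-(\kappa^2+K)P'(\kappa).
\end{equation}
On $M_L$, fix a cutoff $\zeta$ with bounded gradient which vanishes on $\{d\le1\}$ and equals $1$ on $\{d\ge2\}$. If $S=\emptyset$, take $\zeta=1$.

\begin{lemma}\label{L:ric}
One has $\int_{M_L}\zeta^2\kappa^2=2\pi\chi(M)\log L+O(1)$. In particular $\chi(M)\geq0$.
\end{lemma}

\begin{proof}
The integral is scale invariant, so we compute on $M$. Take $P(\kappa)=\frac12\kappa\log(1+\kappa^2)$ in \eqref{eq:ric} and test with $\zeta^2$. Since $\log(2+\kappa^2)$ is integrable,
\[
\int\zeta^2\frac{\kappa^4}{1+\kappa^2}=\int P(\kappa)\,e\cdot\nabla\zeta^2+O(1).
\]
On the support of $\nabla\zeta$ we have $|\kappa|\le CL$, so $P(\kappa)=\kappa\log L+O(L)$ there. Moreover $\int|\nabla\zeta|\le C/L$. Finally, by Gauss--Bonnet, $\int\kappa e\cdot\nabla\zeta^2=\int K\zeta^2=2\pi\chi(M)+O(L^{-2})$.
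\end{proof}

\begin{proposition}\label{P:upper}
If $M$ has a geodesic foliation, then $X(L)\le\big(\frac{2\pi}{15}\chi(M)+o(1)\big)\log L$. If it has one with $S=\emptyset$, then $X(L)\le C$.
\end{proposition}

\begin{proof}
\textbf{Step 1} We construct a phase. Let $\tilde M\to M\setminus S$ be the double cover on which the leaves are oriented, with deck map $\iota$. The form $e^\flat$ is closed and odd under $\iota$. It is bounded, so its periods around the punctures vanish. Its class therefore lies in the odd real cohomology of the surface obtained by filling the punctures. The odd integer classes form a lattice of full rank in this space. A basis of the lattice is represented by smooth odd closed forms which vanish near the punctures.

Add to the form $e^\flat$ of $M_L$ a combination of these forms, with bounded coefficients, so that all periods lie in $4\Z$. We obtain $\phi:\tilde M\to\R/4\Z$ with
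\[
\nabla\phi=e+\beta,\qquad|\beta|+L|\nabla\beta|\le C/L,\qquad\beta=0\ \text{ on }\{d<cL\}.
\]
We normalize it so that $\phi\circ\iota=-\phi$. Even functions of $\phi$, and products of two odd quantities, are then defined on $M_L$. Let $\lambda=|\nabla\phi|$. For $i=1,2$ and for even, $4$-periodic, Lipschitz $F$, we have outside $S$
\begin{equation}\label{eq:two}
\dv(\lambda^{-i}\nabla\phi)=\kappa+O(L^{-2}),\qquad\dv(F(\phi)\kappa e)=F'(\phi)\kappa+O(L^{-2}).
\end{equation}
Define $b=V'(\phi)\lambda^{-2}\nabla\phi-\zeta V(\phi)\kappa e$. By \eqref{eq:two},
\begin{equation}\label{eq:divb}
\dv b=-U(\phi)+R_0+\sum_{x\in S}R_x ,
\end{equation}
where $|R_0|\le CL^{-2}$, and $R_x$ is supported in $B_2(x)$ with $|R_x|\le C/d$.

\textbf{Step 2} We adjust the mass. If $S=\emptyset$, then $M$ is a torus and $e$ is orientable. Otherwise $\tilde M$ would be a torus with no odd cohomology, so $e^\flat$ would be exact and would vanish somewhere. We may thus add a constant to $\phi$. Since $U(t+2)=-U(t)$, some choice of the constant gives $u=U(\phi)$ zero mean.

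If $S\ne\emptyset$, fix $N$ disjoint discs $D_i\Subset M\setminus S$. We obtain $u$ from $U(\phi)$ by making it constant on finitely many balls of bounded radius, with radii chosen by continuity. One ball is centred at each $x\in S$ and changes the mass by $-\int R_x$. One ball is centred at the centre of each $D_i$ and changes the mass by $-\frac1N\int R_0$. By \eqref{eq:divb}, $\int u=0$.

\textbf{Step 3} Let $w=v-V(\phi)$, normalized to have zero mean. Then
\[
\F_L(u)=\frac13|Du|(M_L)+\int uV(\phi)-\frac12\int V'(\phi)^2\lambda^2+\frac12\int|\nabla w|^2 .
\]
Use $uV\le|V|=\frac12(1-V'^2)$ and $1+\lambda^2\ge2\lambda$. We get
\[
\F_L(u)-\tfrac12|M_L|\le C_N+\int F''(\phi)\lambda+\frac12\int|\nabla w|^2,\qquad F''=\frac23\sum_{j\text{ odd}}\delta_j-V'^2 .
\]
The measure $F''$ is even and has zero mean, so $F$ can be taken even, periodic and Lipschitz. By \eqref{eq:two},
\[
\int F''(\phi)\lambda=-\int F'(\phi)\dv(\nabla\phi/\lambda)=-\int_{M_L\setminus S}\dv(F(\phi)\kappa e)+O(1)=O(1).
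\]
In the last step the flux into $S$ is bounded because $|\kappa|\le C/d$.

\textbf{Step 4} By \eqref{eq:divb},
\[
\int|\nabla w|^2=\int\big(b-\nabla(V(\phi))\big)\cdot\nabla w+\int\Big(u-U(\phi)+R_0+\sum_xR_x\Big)w .
\]
The term with $R_0$ is at most $C\|\nabla w\|_2$ by Poincar\'e's inequality on $M_L$. The same bound holds for the terms near $S$, which have zero mean, bounded support and bounded $L^{3/2}$ norm. The average of $w$ over the unit ball at the centre of $D_i$ is at most $C\sqrt{\log L}\,\|\nabla w\|_{L^2(D_i)}+C_N\|\nabla w\|_2$ in absolute value. Summing over $i$ with the Cauchy--Schwarz inequality, we find
\[
\|\nabla w\|_2\le\|\zeta V(\phi)\kappa\|_2+C_N+C\sqrt{(\log L)/N}.
\]
The last term is absent if $S=\emptyset$.

The mean of $V^2$ is $2/15$. Write $V^2-\frac2{15}=F_1'$ with $F_1$ odd and periodic. By \eqref{eq:ric}, $\dv(\kappa^2e)=-\kappa^3-2K\kappa$, so one integration by parts gives $\int F_1'(\phi)\zeta^2\kappa^2=O(1)$. Lemma \ref{L:ric} then yields
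\[
\|\zeta V(\phi)\kappa\|_2^2=\tfrac{4\pi}{15}\chi(M)\log L+O(1).
\]
Let $L\to\infty$ and then $N\to\infty$.
\end{proof}

\section{Preliminary lemmas}\label{S:lem}

Here $u$ is an arbitrary admissible configuration. Balls of $M_L$ with bounded radius are identified with Euclidean balls by normal coordinates. The metric is then Euclidean up to an error $O(L^{-2})$ in every $C^k$. Set $\omega=\pi/2$ and
\[
\psi=u\cos\omega r,\qquad\sigma=n\sin\omega r,\qquad Z=(\psi,\sigma).
\]
Then $|Z|=1$. For exact stripes, $Z$ is the plane wave $Z_{e,c}=(\cos\omega t,-e\sin\omega t)$ with $t=y\cdot e-c$. Let $\mathcal P$ denote the set of these waves.

\begin{lemma}\label{L:sys}
If $\mu(B_{2R})\le1$, then $\|\nabla v\|_{W^{1,4}(B_R)}+|Du|(B_R)\le C_R$ and
\begin{equation}\label{eq:sys}
|D\psi-\omega\sigma|(B_R)+\|\dv\sigma+\omega\psi\|_{L^2(B_R)}+\|\curl\sigma\|_{L^2(B_R)}\le C_R\,\mu(B_{2R})^{1/2}.
\end{equation}
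\end{lemma}

\begin{proof}
The term $W$ bounds $\nabla v$ in $L^2(B_{2R})$. Interior regularity gives the $W^{1,4}$ bound, and so $r\le C_R$ on $B_R$. The perimeter bound follows from $|Du|\le3\mu+hn\cdot Du$, after integrating by parts against a cutoff.

Since $\nabla r=-(u+B)n+m\tau$, we have, with $p(r)=r^{-1}\sin\omega r-\omega\cos\omega r$,
\[
D\psi-\omega\sigma=\cos(\omega r)Du+\omega u\sin(\omega r)(Bn-m\tau),\qquad\dv\sigma+\omega\psi=pB,\qquad\curl\sigma=pm .
\]
For bounded $r$ one has $\cos^2\omega r\le C(1-h)$ and $\sin^2\omega r+p^2\le Ca$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{L:comp}
Let $L_j\to\infty$, and let $\mu_j(O)\to0$ on a bounded connected open set $O$ in normal coordinates. Along a subsequence, and for some $e,c$, we have $u_j\to U(y\cdot e-c)$ in $L^1_{\rm loc}(O)$ and $\nabla v_j\to V'(y\cdot e-c)e$ locally uniformly.
\end{lemma}

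\begin{proof}
Lemma \ref{L:sys} gives compactness. In the limit $r\le1$, $\nabla\psi=\omega\sigma$ and $\Delta\psi=-\omega^2\psi$. Near a point where $|\psi|<1$ write $\psi=\cos\omega t$. Then $|Z|=1$ gives $|\nabla t|=1$, and the equation gives $\Delta t=0$. By Bochner's formula $t$ is affine. By analyticity $Z\in\mathcal P$ on all of $O$. Since $r\le1$, $Z$ determines $u$ and $\nabla v$ almost everywhere.
\end{proof}

We measure the local excess by
\begin{equation}\label{eq:E}
\E(x)=L^{-2}+\int_{M_L}e^{-\dist(x,x')}\,d\mu(x'),\qquad H=\int_{M_L}\E .
\end{equation}
Then $|\nabla\E|\le\E$ and $c\le H\le C(1+\mu(M_L))$. Let $\alpha_R(x)$ be the distance from $Z$ to $\mathcal P$ in $L^2(B_R(x))$.

\begin{proposition}[Linear rigidity]\label{P:rig}
For every $x\in M_L$ one has $\alpha_2(x)^2\le C\E(x)$.
\end{proposition}

\begin{proof}
\textbf{Step 1} We show that for every $\eps>0$
\begin{equation}\label{eq:decay}
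\alpha_1(x)\le\eps\,\alpha_2(x)+C_\eps\big(\mu(B_4(x))+L^{-2}\big)^{1/2}.
\end{equation}
Suppose this fails along a sequence with $C_\eps$ replaced by $j\to\infty$. Set $\delta_j=\alpha_2$. Then $\mu_j(B_4)+L_j^{-2}=o(\delta_j^2)$, and $\delta_j\to0$ by Lemma \ref{L:comp}. Let $Z^0_j\in\mathcal P$ be nearest to $Z_j$ in $L^2(B_2)$. We may assume $Z_j^0\to Z_{e_1,c}$.

The pair $(f_j,g_j)=(Z_j-Z_j^0)/\delta_j$ is bounded in $L^2(B_2)$, with weak limit $(f,g)$. By \eqref{eq:sys}, $Df_j-\omega g_j\to0$ in total variation, while $\dv g_j+\omega f_j$ and $\curl g_j$ tend to zero in $L^2$. Thus $g_j$ is bounded in $H^1_{\rm loc}$ and converges in $L^2_{\rm loc}$. In the limit $\nabla f=\omega g$ and $\Delta f=-\omega^2f$. Then $D(f_j-f)\to0$ locally in total variation. By the planar Sobolev inequality, $f_j\to f$ in $L^2_{\rm loc}$.

Both $Z_j$ and $Z_j^0$ have unit length, up to $O(L_j^{-2})$. Hence $Z_{e_1,c}\cdot(f,g)=0$. With $t=y_1-c$ this reads
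\[
\omega f\cos\omega t=\partial_1f\,\sin\omega t .
\]
So locally $f$ is $\sin\omega t$ times a function of $y_2$. The Helmholtz equation and analyticity give $f=(c_1+c_2y_2)\sin\omega t$. Therefore $(f,g)$ is tangent to $\mathcal P$. Moving $Z_j^0$ within $\mathcal P$ in this direction, we obtain $\alpha_1=o(\delta_j)$. This is a contradiction.

\textbf{Step 2} The set $\mathcal P$ is a compact smooth surface, and restriction to any ball embeds it in $L^2$. So the $L^2$ distances on different balls of comparable size and position are equivalent on $\mathcal P$. Chaining overlapping unit balls gives
\[
\alpha_2(x)\le C\sup_{B_2(x)}\alpha_1+CL^{-2}.
\]
With $\eps$ small, \eqref{eq:decay} becomes $\alpha_1(x)^2\le e^{-4}\sup_{B_2(x)}\alpha_1^2+C\E(x)$. Since $\E\le e^2\E(x)$ on $B_2(x)$, the finite number $Q=\sup\alpha_1^2/\E$ satisfies $Q\le e^{-2}Q+C$. This bounds $\alpha_1$, and hence $\alpha_2$.
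\end{proof}

\begin{lemma}[Wave vector]\label{L:k}
There is $\delta_0>0$ such that $\{\E<\delta_0\}$ carries a smooth vector field $k$, defined up to sign, which is locally a gradient and satisfies
\[
\big||k|-1\big|+|\nabla k|\le C\sqrt\E .
\]
If $Z_{e,c}$ is nearest to $Z$ on $B_2(x)$, then $|k(x)\mp e|\le C\sqrt{\E(x)}$ for one choice of sign.
\end{lemma}

\begin{proof}
Let a bar denote mollification in normal coordinates, with a fixed nonnegative radial kernel supported in $B_{1/2}$. For $Z=Z_{e,c}$ in the plane, $\overline{\sigma\otimes\sigma}$ is a positive multiple of $e\otimes e$. Also $\bar\psi-ie\cdot\bar\sigma$ is a positive constant times $\exp(i\omega(y\cdot e-c))$.

By Proposition \ref{P:rig}, near $x$ the mollified fields differ from those of the nearest plane wave by $C\sqrt{\E(x)}$ in $C^2$. If $\delta_0$ is small, $\overline{\sigma\otimes\sigma}$ therefore has a simple top eigenvalue, with smooth unit eigenvector $\pm N$. Define
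\[
k=\omega^{-1}\nabla\arg(\bar\psi-iN\cdot\bar\sigma).
\]
Changing the sign of $N$ changes the sign of $k$. The estimates follow from the $C^2$ closeness.
\end{proof}

Fix a smooth function $\xi=\xi_0(\E)\in[0,1]$ which equals $1$ on $\{\E\le\delta_0/4\}$ and $0$ on $\{\E\ge\delta_0/2\}$. Then $1-\xi+|\nabla\xi|\le C\E$. Let $\theta\in\R/\pi\Z$ be the angle of $k$ in an oriented orthonormal frame. The \emph{orientation} of $u$ is
\[
q=\xi e^{2i\theta}.
\]
It is a section of the complex line bundle $TM\otimes_{\mathbb C}TM$, whose Euler number is $2\chi(M)$.

We now look at $q$ on large scales. Take $L_j\to\infty$, configurations $u_j$, points $x_j\in M$ and small scales $t_j>0$, and put $\rho_j=t_jL_j$. We use isothermal coordinates centred at $x_j$ and divided by $t_j$. In these the metric of $M_{L_j}$ is $\rho_j^2e^{2f_j}|dy|^2$, with $f_j(0)=0$ and $|\nabla f_j|\le Ct_j$. Two cases occur. In the first, $x_j$, $t_j$ and $f_j=f$ are fixed and $y\in B_1$. In the second, $t_j\to0$, the charts exhaust $\R^2$, and we set $f=0$.

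\begin{proposition}\label{P:blow}
Assume $H_j/\rho_j\to0$. Along a subsequence $q_j\to q=e^{2i\theta}$ in $L^1_{\rm loc}$, and the following holds.
\begin{enumerate}[(i)]
\item On compact sets, $\int|q(y+z)-q(y)|^4\,dy\le C|z|$ for small $z$.
\item If $\Phi(y,\theta)$ is smooth and $\pi$-periodic in $\theta$, with $\partial_\theta\Phi=\lambda e_\theta$, then
\[
\dv\big[\Phi(y,\theta(y))\big]=\dv_y\Phi+\lambda\,e_\theta^\perp\cdot\nabla f .
\]
\item If $t_j\to0$, then $q$ is a zero-state on $\R^2$. For every open $O\Subset\R^2\setminus S$,
\[
\liminf_j\mu_j(O)\ge\frac1{15}\int_O|\nabla\theta|^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $j$ where possible.

\textbf{Step 1} Let $\ell=\log|k|$. Since $k$ is locally a gradient, $\curl(e^{\ell+f}e_\theta)=0$. Together with Lemma \ref{L:k} this gives, in the variable $y$,
\[
e_\theta\cdot\nabla\theta=e_\theta^\perp\cdot\nabla(\ell+f),\qquad|\ell|+\rho^{-1}|\nabla\theta|\le C\sqrt\E .
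\]
For $\Phi$ as in (ii), set $\Sigma=\xi(\Phi-\ell\lambda e_\theta^\perp)$. The terms containing $\nabla\ell$ cancel in its divergence, and we obtain
\begin{equation}\label{eq:ent}
\Sigma=\xi\Phi+O(\sqrt\E),\qquad\dv\Sigma=\xi\big(\dv_y\Phi+\lambda e_\theta^\perp\cdot\nabla f\big)+O(\rho\E+\sqrt\E).
\end{equation}
Since $\int\E\,dy\le CH/\rho^2$, all error terms tend to zero in $L^1_{\rm loc}$.

\textbf{Step 2} Let $\Phi^1,\Phi^2$ be entropies with $\lambda=\cos3\theta$ and $\lambda=\sin3\theta$. Direct integration gives
\[
(\Phi^1(\theta')-\Phi^1(\theta))\wedge(\Phi^2(\theta')-\Phi^2(\theta))=\tfrac14\sin^4(\theta'-\theta).
\]
For compactly supported Lipschitz fields $P,Q$, integration by parts gives
\[
\int P\wedge\partial_1Q=-\int(Q_2\dv P+P_2\dv Q),
\]
and similarly in any direction. Write $D^z$ for the increment by $z$. Integrating along the translations, we get
\[
\Big|\int D^zP\wedge D^zQ\Big|\le2|z|\big(\|Q\|_\infty\|\dv P\|_1+\|P\|_\infty\|\dv Q\|_1\big).
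\]
Apply this to $P=\varphi\Sigma^1$ and $Q=\varphi\Sigma^2$, with a fixed cutoff $\varphi$. By \eqref{eq:ent},
\[
\int\varphi^2|D^zq_j|^4\le C|z|+o(1),
\]
uniformly for small $z$. The Riesz--Kolmogorov theorem gives compactness and (i). Passing to the limit in \eqref{eq:ent} gives (ii), and hence the first claim of (iii).

\textbf{Step 3} For the lower bound we may assume that $\mu_j(O)$ is bounded. Put $w=\min(r,1)^4$ and $T=w\,\tau\otimes\tau$. Then
\[
\dv T=-\frac wrB\,n+\Big(w'-\frac wr\Big)m\,\tau .
\]
Thus $|\dv T|^2\le Ca(B^2+m^2)$ and $(n\cdot\dv T)^2\le w\,aB^2$. These quantities have scale invariant integrals. So $\dv T$ is bounded in $L^2(O)$, and for $Y\in C_c^\infty(O;\R^2)$
\[
3\mu_j(O)\ge\int2(Y\cdot n)(n\cdot\dv T)-w\,(Y\cdot n)^2-o(1).
\]

For each fixed $R$, the excess in the ball of $M_{L_j}$ with radius $R$ and centre $y$ tends to zero in measure with respect to $y$. Lemmas \ref{L:comp} and \ref{L:k} apply on these balls. Letting $R\to\infty$, they show that $n\otimes n\to e_\theta\otimes e_\theta$ in measure and that $w\rightharpoonup\int_0^1r^4\,dr=\frac15$. Therefore $\dv T\rightharpoonup\frac15\dv(e_\theta^\perp\otimes e_\theta^\perp)$ in $L^2(O)$, and
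\[
\liminf_j3\mu_j(O)\ge\frac15\int-2(Y\cdot e_\theta)\,e_\theta^\perp\cdot\nabla\theta-(Y\cdot e_\theta)^2 .
\]
Take the supremum over $Y$ and use $e_\theta\cdot\nabla\theta=0$.
\end{proof}

\section{Proof of Theorems \ref{T:closed} and \ref{T:pattern}}

\subsection{Setting the scales}

In this section lengths are measured on $M$. Fix a nonnegative radial mollifier $\eta$, and let $\eta_s$ be its rescaling by $s$. By Lemma \ref{L:entire}, we can take its support so small that every zero-state on $\R^2$ satisfies
\begin{equation}\label{eq:eta}
|\eta_s*q-q|\le\tfrac12\quad\text{on }\{\dist(\cdot,S)\ge s\}.
\end{equation}
For a section $q$ on $M$, let $q^t$ be its mollification with $\eta_t$, defined by the exponential map and parallel transport. Let $\N(t)$ be the open $10t$-neighbourhood of the zero set of $q^t$.

Consider sections $q_j$ with $|q_j|\le1$, and scales $t_j\to0$. We call $(q_j,t_j)$ \emph{admissible} if, for any centres $x_j$, every subsequence of the rescaled sections has a further subsequence converging in $L^1_{\rm loc}(\R^2)$ to a zero-state. Such a limit is called a \emph{blow-up}. By Proposition \ref{P:blow}, orientations are admissible whenever $t_j\to0$ and $H_j/(t_jL_j)\to0$.

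\subsection{Decomposition of $M$}

We split $M$ into $\N(t)$ and its complement, where $q^t$ does not vanish. The \emph{degree} of a component of $\N(t)$ is the total index of $q^t$ in it.

\begin{lemma}\label{L:dec}
Let $(q_j,t_j)$ be admissible and $\Lambda\ge10$. For large $j$ the following holds.
\begin{enumerate}[(i)]
\item Every component of $\N(t_j)$ has diameter at most $Ct_j$ and degree $1$ or $2$. Consequently $\chi(M)\ge0$, and there are at most $2\chi(M)$ components.
\item The set $\N(t_j)$ contains $\N(t_j/\Lambda)$. It also contains the zeros of $q_j^{st_j}$ for all $s\in[1/\Lambda,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In any blow-up $q$, the sections $q_j^{st_j}$ converge to $\eta_s*q$ locally uniformly, and uniformly in $s\in[1/\Lambda,1]$. By \eqref{eq:eta}, on bounded sets and for large $j$ we have two facts.
\begin{enumerate}[(a)]
\item The zeros of $q_j^{st_j}$ lie at distance less than $s$ from $S$.
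\item Every $y_0\in S$ lies within distance $3$ of a zero of $q_j^{t_j}$.
\end{enumerate}
For (b), recall that $S$ has at most two points. One of the circles of radius $1$ and $3$ about $y_0$ stays at distance at least $1$ from $S$. The degree on that circle is the enclosed charge, which is positive.

If (ii) failed along a subsequence, a blow-up centred at offending points would contradict (a) and (b).

For (i), centre a blow-up at a zero in an offending component. Then $S\neq\emptyset$. If $\operatorname{diam}S<2$, all zeros in a large ball belong to one component, whose degree is the total charge. Otherwise the zeros lie in two disjoint unit discs, each of degree $1$, and the component contains the zeros of one or both discs. In either case the diameter is bounded by an absolute constant and the degree is $1$ or $2$. Finally, the degrees add up to $2\chi(M)$ by the Poincar\'e--Hopf theorem.
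\end{proof}

\subsection{Proof of Theorem \ref{T:pattern}}\label{S:proof}

By \eqref{eq:cal} we have $H=o(L)$. Applying Proposition \ref{P:blow} in finitely many fixed charts, we may assume $q_L\to q$ in $L^1(M)$. Properties (i) and (ii) of that proposition hold for $q$. By a diagonal argument, $(q,t_j)$ is admissible for every sequence $t_j\to0$.

\textbf{Step 1} We locate the singular set. Lemma \ref{L:dec} applies to $q$ at all small scales, and in particular $\chi(M)\ge0$. For small $t_0$ and $t_i=10^{-i}t_0$, the sets $\overline{\N(t_i)}$ decrease to a set $S$ with at most $2\chi(M)$ points.

Consider a blow-up at scales from the sequence $t_i$, with centres in a compact subset of $M\setminus S$. By (b) it has no singular point, so it is constant. Therefore $q$ has vanishing mean oscillation, locally uniformly in $M\setminus S$.

\textbf{Step 2} We orient $q$ locally. Work in a disc $O\Subset M\setminus S$ with isothermal coordinates, and let $q_\eps=\eta_\eps*q$. By Step 1, $|q_\eps|\to1$ and $\eps|\nabla q_\eps|\to0$ uniformly. So $q_\eps=|q_\eps|e^{2i\theta_\eps}$, with $\theta_\eps$ real and continuous in $(\eps,y)$. At Lebesgue points $\theta_\eps$ converges to a real function $\theta$ with $q=e^{2i\theta}$.

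Fix $y$ and $\delta>0$. By the weak type inequality for the maximal function, the following holds for all $y'\in B_\eps(y)$ outside a set of relative measure $o(1)$: one has $|q_{\eps'}(y')-q_\eps(y)|\le\delta$ for all $\eps'\le\eps$. For such $y'$, continuity in $\eps'$ gives $|\theta(y')-\theta_\eps(y)|\le C\delta$. Hence
\begin{equation}\label{eq:vmo}
\frac1{|B_\eps|}\int_{B_\eps(y)}|e_\theta-e_{\theta_\eps(y)}|\longrightarrow0\quad\text{uniformly in }y\in O .
\end{equation}

\textbf{Step 3} We show that $e_\theta$ is geodesic. The map $\theta\mapsto e_\theta^\perp$ is not $\pi$-periodic, so we replace it by an entropy which agrees with it near $\theta_\eps$. Choose a smooth $p$ with $p(t+\pi)=-p(t)$ and $p=1$ on $[-\pi/4,\pi/4]$. Apply Proposition \ref{P:blow}(ii) to
\[
\Phi_\eps(y,\theta)=p'(\theta-\theta_\eps(y))\,e_\theta-p(\theta-\theta_\eps(y))\,e_\theta^\perp,\qquad\lambda=(p''+p)(\theta-\theta_\eps).
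\]
The term $\dv_y\Phi_\eps$ is bounded by $C|\nabla\theta_\eps|=o(1/\eps)$. It vanishes unless $|q-q_\eps|\ge1$. By Proposition \ref{P:blow}(i), the set where this happens has measure at most $C\eps$. So $\dv_y\Phi_\eps\to0$ in $L^1$.

Letting $\eps\to0$ gives $-\dv e_\theta^\perp=e_\theta^\perp\cdot\nabla f$, that is, $\curl(e^fe_\theta)=0$. Write $e^fe_\theta=\nabla\phi$. By \eqref{eq:vmo}, the Riemannian norms of the gradients of the mollifications of $\phi$ tend to $1$ locally uniformly. Lemma \ref{L:eik} now shows that $q$ defines a geodesic foliation $\pm e$ with singular set contained in $S$.

\textbf{Step 4} For each $R$, the excess of $u_L$ in the ball of radius $R/L$ about $x$ tends to zero in measure with respect to $x$. By Lemmas \ref{L:comp} and \ref{L:k}, on most of these balls $u_L$ is close to stripes with orientation $q_L(x)$. Since $q_L\to q$, this proves \eqref{eq:pattern}. \qed

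\subsection{Proof of Theorem \ref{T:closed}}\label{S:log}

\textbf{Step 1} Lemma \ref{L:fibre} and \eqref{eq:cal} give $-C\le X(L)\le CL$. If $\liminf X(L)/L=0$, then Theorem \ref{T:pattern} yields a geodesic foliation. By Lemma \ref{L:ric} there is none when $\chi(M)<0$. This proves (i).

If a torus has a geodesic foliation, then $X(L)=o(L)$ by Proposition \ref{P:upper}. Theorem \ref{T:pattern} then gives a foliation without singular points. A second use of Proposition \ref{P:upper} proves (ii).

\textbf{Step 2} For (iii), only the lower bound remains. Since $4\pi/15<1$, we may assume $\mu(M_L)\le\log L$. Any choice of scales in $I_L=[L^{-1}\log^2L,\,1/\log L]$ is then admissible. Fix a large $\Lambda$. We claim that, for large $L$ and all $t\in I_L$,
\begin{equation}\label{eq:shell}
\mu\big(\N(t)\setminus\N(t/\Lambda)\big)\ge\frac{4\pi}{15}(\log\Lambda-C_0),
\end{equation}
with an absolute constant $C_0$.

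Take a sequence which violates this. Choose one zero in each of the at most four components of $\N(t_j)$. Pass to a subsequence along which their mutual distances, divided by $t_j$, converge in $[0,\infty]$. Keep one zero from each class of points at finite distance, and blow up at these points. The blow-ups describe disjoint regions of $M$, and their charges add up to $2\chi(M)=4$.

In each blow-up, let $O=\{12/\Lambda<\dist(\cdot,S)<5\}$. By (a) and (b), $O$ is eventually contained in $\N(t_j)\setminus\N(t_j/\Lambda)$. Each unit of charge has its own half-plane from Lemma \ref{L:entire}. This half-plane contributes at least $\pi\log(5\Lambda/12)-\pi$ to $\int_O|\nabla\theta|^2$, where the term $-\pi$ accounts for the disc removed around the other singular point. Proposition \ref{P:blow}(iii) now gives \eqref{eq:shell}, a contradiction.

\textbf{Step 3} By Lemma \ref{L:dec}(ii), the sets in \eqref{eq:shell} are disjoint for $t=\Lambda^{-i}/\log L$. There are $(1-o(1))\log L/\log\Lambda$ such scales in $I_L$. Summing and using \eqref{eq:cal},
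\[
\liminf_{L\to\infty}\frac{X(L)}{\log L}\ge\frac{4\pi}{15}\Big(1-\frac{C_0}{\log\Lambda}\Big).
\]
Let $\Lambda\to\infty$. \qed

\section{Proof of Theorem \ref{T:plane}}\label{S:plane}

Now $M$ is a planar domain. We write $d$ for the distance to $\partial M$, $\nu=\nabla d=e_{\theta_\nu}$ near $\partial M$, and $\kappa_\partial$ for the curvature of the boundary.

\textbf{Step 1} We adapt the previous estimates. Integrating \eqref{eq:boch} with the Neumann condition replaces $\int KG$ by $\int_{\partial M_L}\kappa_\partial G(r)$, where $|\kappa_\partial|\le C/L$. We have $G\le C+C(r-2)_+$. On $\{r>2\}$,
\[
r+|\nabla r|\le r+1+a(B^2+m^2)+a^{-1}\le C\big(a(B^2+m^2)+W\big).
\]
The trace inequality for $(r-2)_+$ gives $\int_{\partial M_L}G\le C(L+\mu(M_L))$. So \eqref{eq:cal} still holds.

Add the term $\exp(-\dist(x,\partial M_L))$ to $\E$ in \eqref{eq:E}. The bound $\alpha_1^2\le C\E$ is then trivial near the boundary, and the interior results of Section \ref{S:lem} hold with the same proofs. In Proposition \ref{P:blow} we integrate $\E$ only over an interior region.

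The construction of Lemma \ref{L:fibre} has zero flux through the boundary, so $X(L)\le CL$. In a disc, use it with radial fibres, cut starting from the boundary. By \eqref{eq:cell}, $X(L)\le\frac{2\pi}{15}\log L+C$. In an annulus of constant width, use the normal segments as fibres and cut them into equal pieces of length $2l$, with $l=1+O(1/L)$. The flat energy density becomes $\frac1{3l}+\frac{l^2}6=\frac12+O(L^{-2})$. There is no term linear in $\kappa$, by symmetry. Hence $X(L)\le C$.

From now on assume $\mu(M_L)=o(L)$ along a sequence. Along a subsequence, $q_L$ converges in $L^1(M)$ to a zero-state $q=e^{2i\theta}$. We shall show that $M$ is one of the two exceptional domains and that $e_\theta=\pm\nabla d$.

\textbf{Step 2} We prove the boundary condition
\begin{equation}\label{eq:bc}
\lim_{\delta\to0}\frac1\delta\int_{\{d<\delta\}}\sin^2\big(2(\theta-\theta_\nu)\big)=0 .
\end{equation}
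Fix a large $R$. Outside a set of boundary points of relative length $o(1)$, the excess in the surrounding ball of $M_L$ with radius $3R$ tends to zero. By Lemma \ref{L:comp}, limits at such points are exact stripes in a half-disc. The weak Neumann condition passes to the limit, because $\nabla v$ is bounded in $L^2$ up to the boundary. So $V'(y\cdot e-c)\,e\cdot\nu=0$ on the diameter, and $e$ is parallel or orthogonal to $\nu$. Hence, on the strip $\{R<Ld<R+1\}$, the quantity $\sin2(\theta_L-\theta_\nu)$ tends to zero in relative measure.

Given $\eps>0$, choose $\beta\in C_c^\infty(0,\pi/2)$ with $0\le\beta\le\eps$ and $\int\beta/\cos^2=2\pi$. This is possible because $\cos^{-2}$ is not integrable. Extend $\beta$ by zero to $[0,\pi]$ and then periodically, and set $F(t)=\sin^22t-\beta(t)$. Then $\int_0^\pi F/\cos^2=0$, so
\[
\Phi_0(t)=\Big(F(t),\ F(t)\tan t-\int_0^t\frac F{\cos^2}\Big)
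\]
is an entropy. Let $\Phi(y,\theta)$ be $\Phi_0(\theta-\theta_\nu)$ rotated by the angle $\theta_\nu$. Then $\Phi\cdot\nu=F(\theta-\theta_\nu)$.

Test \eqref{eq:ent}, with $\rho=L$, against the piecewise linear function of $d$ which vanishes for $d\le R/L$ and for $d\ge\delta$, and equals $1$ at $d=(R+1)/L$. The term from the inner strip tends to zero as $L\to\infty$, because $F(0)=F(\pi/2)=0$. We are left with
\[
\Big|\frac1\delta\int_{\{d<\delta\}}F(\theta-\theta_\nu)\Big|\le C_\eps(\delta+e^{-R/2}).
\]
Let $R\to\infty$, then $\delta\to0$, then $\eps\to0$. This gives \eqref{eq:bc}.

\textbf{Step 3} We follow the maximal segments of Theorem \ref{T:GMPS}. They end on $S\cup\partial M$. Parametrize those crossing a short transversal by $(s,t)\mapsto x(s)+te(s)$, with $e$ Lipschitz. This map is injective. For almost every $s$, its Jacobian is affine in $t$ and nonzero inside the segment. So it is nonzero at one end at least. Call such an end \emph{regular}.

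We claim that almost every regular end lies on $\partial M$, with the segment orthogonal to $\partial M$ there. If not, one of the following occurs for a set of $s$ of positive measure, on which the Jacobian is bounded below near the end. We apply the area formula in each case.
\begin{itemize}
\item The segments end at the same point of $S$. They then cover an area at least $c\delta$ in a disc of radius $\delta$, which is impossible.
\item They end tangentially to $\partial M$. They then cover an area at least $c\sqrt\delta$ in $\{d<\delta\}$, which is impossible.
\item They meet $\partial M$ at angles in a compact subset of $(0,\pi/2)$. This contradicts \eqref{eq:bc}.
\end{itemize}

Thus almost every point of $M$ lies on a segment which starts at some $y\in\partial M$ in the direction $\nu(y)$. Along it the Jacobian is proportional to $1-\kappa_\partial(y)t$. The other end is either the centre of curvature of $\partial M$ at $y$, or a second orthogonal intersection with $\partial M$.

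\textbf{Step 4} We use analyticity. Let $\Gamma$ be a component of $\partial M$.

Suppose the first possibility occurs for a subset of $\Gamma$ of positive length. We show that $\Gamma$ is a circle, necessarily the outer boundary. Otherwise only countably many points of $\Gamma$ have their centre of curvature in $S$. So an arc of the evolute of $\Gamma$ lies in $\partial M$. Then an arc of $\Gamma$ is an involute of a closed analytic curve. By analytic continuation the whole involute lies in $\Gamma$. This is absurd, because the involute is unbounded.

Suppose the second possibility occurs for a subset of $\Gamma$ of positive length. The length of the normal chord is locally analytic in $y$, and its derivative vanishes at orthogonal intersections. So it equals a constant $w$ on an arc. By analytic continuation, $y\mapsto y+w\nu(y)$ maps $\Gamma$ into a component $\Gamma'$ and reverses $\nu$. The same map defined on $\Gamma'$ is its inverse. Hence $1-w\kappa_\partial$ never vanishes on $\Gamma$, and it is positive by Step 3.

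This map reverses the boundary orientation and has no fixed point, so $\Gamma'\ne\Gamma$. The total curvatures of $\Gamma$ and $\Gamma'$ are opposite, so one of them is the outer boundary. The map $(y,t)\mapsto y+t\nu(y)$ is a local diffeomorphism on $\Gamma\times[0,w]$ and is injective on the boundary. It is therefore a diffeomorphism onto the annulus between $\Gamma$ and $\Gamma'$. Since $M$ is connected, there is only one such pair of components, and the first possibility cannot occur as well.

We conclude that $M$ is contained in a disc or in an annulus of constant width. Moreover, almost every point of $M$ lies on a full radius, or a full normal segment, contained in $M$. This excludes further holes. So $M$ is the disc or the annulus, and $e_\theta=\pm\nabla d$. This proves (ii) and (iii). The convergence \eqref{eq:pattern} follows as in Section \ref{S:proof}.

\textbf{Step 5} It remains to prove the lower bound in the unit disc, where we may assume $\mu(M_L)\le\log L$. By Step 4, $q_L$ converges to the radial field. Choose $t_0=t_0(L)\ge1/\log L$ tending to zero so slowly that $q_L^{t_0}$ has no zeros in $B_{3/4}\setminus B_{1/4}$ and has degree $2$ on $\partial B_{1/2}$.

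The proof of Lemma \ref{L:dec} is local. Part (ii), applied successively at the scales $\Lambda^{-i}t_0$, shows that $q_L^t$ has no zeros near $\partial B_{1/2}$ for $L^{-1}\log^2L\le t\le t_0$. Hence its degree on that circle is $2$ at all these scales. Steps 2 and 3 of Section \ref{S:log} now apply in $B_{1/2}$, with total charge $2$ in place of $4$. They give $X(L)\ge(\frac{2\pi}{15}-o(1))\log L$. \qed

\end{document}
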